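\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\IP}{\mathrm{IP}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\COM}{COM}

\begin{document}

\title[Uniform multiple recurrence]{The polynomial patterns of uniform multiple recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
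Furstenberg asked whether every topological dynamical system has a point which
returns near itself at the times $n,2n,\ldots,dn$ for a syndetic set of $n$.
Huang, Shao and Ye showed that it need not. We decide the question for every
finite family of integral polynomials vanishing at zero, in any number of
variables. The answer is positive exactly when the family satisfies an explicit
condition of linear algebra. For linear forms the condition is that no two of
them are proportional.

For the families satisfying the condition we show that pro-nilfactors control the
joint orbit of every tuple of points in arbitrary minimal systems, with syndetic
hitting times. For all the other families a single minimal system is a
counterexample.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, a \emph{system} $(X,T)$ consists of a compact metric space $(X,\rho)$
and a homeomorphism $T$ of $X$. It is \emph{minimal} if all orbits are dense, and
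\emph{weakly mixing} if $T\times T$ is topologically transitive. A subset of $\Z^r$
is \emph{syndetic} if finitely many of its translates cover $\Z^r$. Thus a set fails
to be syndetic exactly when it misses a translate of each finite set. A point $x$
has a minimal orbit closure if and only if
$N_T(x,U)=\{n\in\Z:T^nx\in U\}$ is syndetic for all neighborhoods $U$ of $x$.
Such a point is called \emph{minimal} or \emph{uniformly recurrent}.

\medskip

Every system has a uniformly recurrent point. By the multiple Birkhoff recurrence
theorem \cite{FW}, every system also has a point $x$ for which $(x,\ldots,x)$ is
recurrent under $T\times T^2\times\cdots\times T^d$. Furstenberg
\cite[Page 231]{F81} asked whether the two statements can be combined, that is,
whether $(x,\ldots,x)$ can be taken to be uniformly recurrent.
Huang, Shao and Ye \cite{HSY21} gave a negative answer: there is a horocycle map
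with no such point for $T^p\times T^q$, whenever $p\neq q$ are coprime positive
integers.

The answer changes with the pattern of iterates. Shao and Ye \cite{SY} proved that
if the times $n,2n,\ldots,dn$ are replaced by the finite sums of $n_1,\ldots,n_r$,
then every point of a minimal system returns for a syndetic set of
$(n_1,\ldots,n_r)$. Other positive results restrict the system \cite{GJY,LO}, or
settle for piecewise syndetic sets of returns \cite{HSY21,HSY23}. In this paper we
determine all polynomial patterns for which Furstenberg's question has a positive
answer.

\medskip

An \emph{integral polynomial} is a polynomial with rational coefficients which maps
$\Z^r$ to $\Z$. A \emph{pattern} is a non-empty finite set $P$ of non-zero integral
polynomials on $\Z^r$ vanishing at $0$. For $x\in X$ and $U\subset X$ put
$$N_P(x,U)=\{n\in\Z^r:\ T^{p(n)}x\in U\ \text{for all}\ p\in P\}.$$
We say that $x$ is \emph{uniformly recurrent along $P$} if $N_P(x,U)$ is syndetic for
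all neighborhoods $U$ of $x$. When $P$ consists of linear forms, this means that
$(x,\ldots,x)$ is a minimal point of the $\Z^r$-action $n\mapsto\prod_{p\in P}T^{p(n)}$.

For $v\in\Z^r$ let $\Delta_vp(n)=p(n+v)-p(n)$. We say that \emph{$p$ can be moved
while $q$ is fixed} if there is $v\in\Z^r$ such that
$$\Delta_vp\ \text{is a non-zero constant}\qquad\text{and}\qquad \Delta_vq=0.$$
A pattern is \emph{triangular} if it can be listed as $p_1,\ldots,p_d$ so that, with
$p_0=0$, the polynomial $p_i$ can be moved while $p_j$ is fixed whenever
$0\le j<i\le d$. The vector $v$ may depend on both $i$ and $j$. Our main result is

\medskip
\noindent{\bf Theorem A:} {\it For a pattern $P$ the following are equivalent.
\begin{enumerate}
\item $P$ is triangular.
\item Every system has a point which is uniformly recurrent along $P$.
\item Every minimal system has a dense $G_\delta$ set of such points.
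\item For every minimal system $(X,T)$ and every non-empty open $U\subset X$, the set
$N_P(x,U)$ is syndetic for some $x\in X$.
\item For every uniformly recurrent sequence $\chi\in\{1,\ldots,k\}^\Z$, $k\in\N$,
there is $a\in\Z$ such that
$\{n\in\Z^r:\chi(a+p(n))=\chi(a)\ \text{for all}\ p\in P\}$ is syndetic.
\end{enumerate}}
\medskip

Here are some special cases.
\begin{itemize}
\item A set of linear forms is triangular if and only if no two of them are
proportional. So proportional iterates, the obstruction found in \cite{HSY21}, are the
only obstruction for linear patterns. For instance, the answer is positive for
$\{m,\,n,\,m+n,\,m-n,\,5m+7n\}$ and negative for $\{n,-n\}$.
\item In one variable the only triangular patterns are $\{cn\}$. Thus there is a system
with no point uniformly recurrent along $n^2$.
\item The pattern $\{m,\,n,\,l+n^2,\,l+m+n^2\}$ is triangular, while
$\{m+n^2,\,n+m^2\}$ is not.
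\item For $P=\{m+q_1(n),\ldots,m+q_d(n)\}$ with $d\ge2$, the return sets in a minimal
system are piecewise syndetic \cite[Theorem E]{HSY23}. This pattern is triangular if
and only if all $q_i$ are linear.
\end{itemize}

The negative half of Theorem A holds in the following uniform form. For the patterns
$\{pn,qn\}$ above it is due to Huang, Shao and Ye \cite[Theorem 3.3]{HSY21}.

\medskip
\noindent{\bf Theorem B:} {\it There is a minimal system $(X,T)$ with the following
property. For every pattern $P$ which is not triangular there is $\delta>0$ such that
$N_P(x,U)$ is not syndetic for any $x\in X$ and any $U\subset X$ with $\diam U<\delta$.}
\medskip

The positive half comes from a statement about all orbits of all minimal systems.
Each minimal system has a maximal $\infty$-step pro-nilfactor (see Section 4), which is
trivial if the system is weakly mixing.

\medskip
\noindent{\bf Theorem C:} {\it Let $\{p_1,\ldots,p_d\}$ be a triangular pattern. For
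$1\le i\le d$ let $(X_i,T_i)$ be a minimal system, let
$\pi_i:(X_i,T_i)\to(Z_i,T_i)$ be the map onto its maximal $\infty$-step pro-nilfactor,
let $x_i\in X_i$ be any point, and let $U_i\subset X_i$ be open. If
$$\{n\in\Z^r:\ T_i^{p_i(n)}\pi_i(x_i)\in\Int\pi_i(U_i),\ 1\le i\le d\}$$
is not empty, then
$$\{n\in\Z^r:\ T_i^{p_i(n)}x_i\in U_i,\ 1\le i\le d\}$$
is syndetic.}
\medskip

That pro-nilfactors are topological characteristic factors was discovered by Glasner,
Huang, Shao, Weiss and Ye \cite{GHSWY}. Polynomial versions are due to Qiu \cite{Qiu},
to Huang, Shao and Ye \cite{HSY23}, and to Glasscock, Koutsogiannis, Le, Moreira,
Richter and Robertson \cite{GKLMRR}. These theorems concern residual sets of points, or
return times of open sets. In Theorem C there is no exceptional point and the visits
have bounded gaps. By Theorem B, this fails for every pattern which is not triangular.
The case of finite sums in one weakly mixing system is contained in \cite{SY}.

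\medskip

Section 2 treats proportional iterates, by adapting the horocycle argument of
\cite{HSY21} to a non-orientable surface. Section 3 treats the remaining
non-triangular patterns and proves Theorem B. Theorems C and A are proved in Section 4.

\section{Proportional iterates in horocycle flows}

\subsection{Linear directions of a polynomial}

For an integral polynomial $p$ on $\Z^r$ let
$$H_p=\{v\in\Z^r:\Delta_vp\ \text{is constant}\},$$
and denote this constant by $\ell_p(v)$. Then $H_p$ is a subgroup of $\Z^r$ and
$\ell_p:H_p\to\Z$ is a homomorphism. Let $K_p=\ker\ell_p$. So $p$ can be moved while $q$
is fixed if and only if $\ell_p$ does not vanish on $H_p\cap K_q$.

The group $\Z^r/H_p$ is torsion free. Indeed, if $jv\in H_p$ with $j\in\N$, then for each
$n$ the polynomial $t\mapsto p(n+tjv)-p(n)-t\ell_p(jv)$ vanishes on $\Z$, and hence at
$t=1/j$.

\begin{de}
A system $(X,T)$ \emph{rejects} a pattern $P$ if there is $\delta>0$ such that $N_P(x,U)$
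is not syndetic for any $x\in X$ and any $U\subset X$ with $\diam U<\delta$.
\end{de}

If $(X,T)$ rejects $P$, then it rejects every pattern containing $P$. Moreover every
subsystem of $X$ rejects $P$, and by uniform continuity so does every extension of $X$.

\subsection{A lemma on commensurators}

Let $G=PGL(2,\R)$ be the full isometry group of the hyperbolic plane and let
$G^0=PSL(2,\R)$. For $t\in\R$ and $\lambda\neq0$ put
$$h_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
a_\lambda=\begin{pmatrix}\lambda&0\\0&1\end{pmatrix},\qquad\text{so that}\qquad
a_\lambda h_t=h_{\lambda t}a_\lambda .$$
We work in $G$ in order to allow $\lambda<0$. For a lattice $\Gamma$, let $\COM(\Gamma)$
be the group of $g\in G$ such that $\Gamma\cap g\Gamma g^{-1}$ has finite index in both
$\Gamma$ and $g\Gamma g^{-1}$.

\begin{lem}\label{lem-lattice}
There is a cocompact lattice $\Gamma$ of $G$, not contained in $G^0$, such that no element
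of $\COM(\Gamma)$ is conjugate to $h_sa_\lambda$ with $s\in\R$ and
$\lambda\in\Q\setminus\{0,1\}$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the closed non-orientable surface with $\chi(\Sigma)=-3$. Its
Teichm\"uller space $\mathcal T(\Sigma)$ is a connected real analytic manifold of
dimension $9$. Each point of it gives a torsion free cocompact lattice
$\Gamma\not\subset G^0$. We show that almost every point will do.

Only countably many points give arithmetic lattices. For the others $\COM(\Gamma)$ is
discrete, by Margulis' theorem \cite[Chapter 6]{Zimmer}. Suppose that it is discrete and
larger than $\Gamma$. Then $\Sigma$ covers the corresponding hyperbolic orbifold $O$ with
degree at least $2$, so $\chi(O)\ge-3/2$. Let $|O|$ be the underlying surface, and let $O$
have $k$ cone points and $l$ corner points. Then $\chi(|O|)-\chi(O)\ge k/2+l/4$, and by
\cite[Corollary 13.3.7]{Thurston}
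$$\dim\mathcal T(O)=-3\chi(|O|)+2k+l\le\chi(|O|)-4\chi(O)\le 8 .$$
Up to isotopy there are countably many such coverings. Each induces a smooth map
$\mathcal T(O)\to\mathcal T(\Sigma)$, whose image is a null set. Hence
$\COM(\Gamma)=\Gamma$ almost everywhere.

The length of a closed geodesic in a given free homotopy class is an analytic function on
$\mathcal T(\Sigma)$. It is not constant: the geodesic crosses some simple closed geodesic,
and by the collar lemma its length tends to infinity when the latter is pinched. So, almost
everywhere, no closed geodesic has as its length the logarithm of a rational number.

Take $\Gamma$ with both properties. For $\lambda\ne1$ the element $h_sa_\lambda$ is
conjugate to $a_\lambda$. It has order $2$ if $\lambda=-1$, and otherwise it has
translation length $\big|\log|\lambda|\big|>0$. For rational $\lambda$ neither can occur
in $\Gamma$.
\end{proof}

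\subsection{No syndetic returns for proportional iterates}

We use the following consequence of Ratner's equidistribution theorem \cite{R91} and her
classification of the joinings of horocycle flows \cite{R83}. See also \cite{GW94} and
\cite[Section 2]{HSY21}.

\begin{thm}[Ratner]\label{thm-Ratner}
Let $\Gamma^0$ be a cocompact lattice of $G^0$ and $g,g'\in G^0$. If
$\{(h_tg\Gamma^0,h_tg'\Gamma^0):t\in\R\}$ is not dense in $(G^0/\Gamma^0)^2$, then
$g^{-1}h_sg'\in\COM(\Gamma^0)$ for some $s\in\R$.
\end{thm}

Fix $\Gamma$ as in Lemma \ref{lem-lattice}, and let $X_\Gamma=G/\Gamma$.

\begin{prop}\label{prop-horo}
Let $\{p,\lambda p\}$ be a pattern with $\lambda\in\Q\setminus\{0,1\}$ and $\ell_p\neq0$.
Then $(X_\Gamma,h_1)$ rejects $\{p,\lambda p\}$.
\end{prop}

\begin{proof}
Put $\Gamma^0=\Gamma\cap G^0$. Since $\Gamma\not\subset G^0$, we may identify $X_\Gamma$
with $G^0/\Gamma^0$.

\medskip
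\noindent{\bf Claim:} {\it For every $x\in X_\Gamma$ the set
$\{(h_tx,h_{\lambda t}x):t\in\R\}$ is dense in $X_\Gamma\times X_\Gamma$.}
\medskip

Write $x=g\Gamma$ with $g\in G^0$, and choose $\gamma\in\Gamma$ with
$g'=a_\lambda^{-1}g\gamma\in G^0$. The set in the Claim is the image of
$\{(h_tg\Gamma,h_tg'\Gamma):t\in\R\}$ under $\mathrm{id}\times a_\lambda$. If it is not
dense, then Theorem \ref{thm-Ratner} gives
$g^{-1}h_sa_{1/\lambda}g\gamma\in\COM(\Gamma)$ for some $s$. This contradicts Lemma
\ref{lem-lattice}, and the Claim follows.

By the same lemma $a_\lambda$ has no fixed point in $X_\Gamma$. Let
$\delta=\min_y\rho(y,a_\lambda y)>0$, and let $\diam U<\delta$. The compact set
$C=\{(y,a_\lambda y):y\in X_\Gamma\}$ is invariant under the flow
$h_t\times h_{\lambda t}$ and disjoint from $\overline U\times\overline U$. By the Claim,
the orbit of $(x,x)$ comes arbitrarily close to $C$. Hence
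$$E=\{t\in\R:(h_tx,h_{\lambda t}x)\in U\times U\}$$
misses arbitrarily long intervals.

Choose $e\in H_p$ with $\ell_p(e)\ne0$, and let $F\subset\Z^r$ be finite. As
$p(v+je)=p(v)+j\ell_p(e)$, there is $j\in\Z$ such that $p(F+je)$ is disjoint from $E$.
Then $F+je$ is disjoint from $N_{\{p,\lambda p\}}(x,U)$.
\end{proof}

\section{Non-syndetic return times}

This section contains the proof of Theorem B. We first construct a subshift in which
polynomial orbits can be steered at will, whatever the starting points are.

\subsection{A subshift with dense polynomial orbits}

Call a family $q_1,\ldots,q_m$ of integral polynomials \emph{admissible} if all $q_l$ and
all $q_l-q_{l'}$ with $l\ne l'$ are non-constant. Let $S$ be the shift on $\{0,1\}^\Z$.

\begin{thm}\label{thm-Y}
There is a non-empty subshift $Y\subset\{0,1\}^\Z$ without fixed points such that for every
admissible family $q_1,\ldots,q_m$ on $\Z^r$ and all $y_1,\ldots,y_m\in Y$ the set
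$$\{(S^{q_1(n)}y_1,\ldots,S^{q_m(n)}y_m):n\in\Z^r\}$$
is dense in $Y^m$.
\end{thm}

For $q_l(n)=ln$ this property is shared by doubly minimal systems \cite{AM85,Weiss}. Our
construction is random, in the spirit of Ornstein \cite{Ornstein}. By a \emph{mixing sofic
shift} we mean the set of label sequences of bi-infinite paths in a finite directed graph
with primitive adjacency matrix, whose vertices are labelled by $0$ and $1$.

\begin{lem}\label{lem-sofic}
Let $\Sigma$ be a mixing sofic shift, let $q_1,\ldots,q_m$ be an admissible family on $\Z$,
and let $k\in\N$. There is a mixing sofic shift $\Sigma'\subset\Sigma$ with the following
property. For all $y_1,\ldots,y_m\in\Sigma'$ and all words $u_1,\ldots,u_m$ of $\Sigma$ of
length $2k+1$, there is $n\in\N$ such that
\begin{equation}\label{eq-windows}
y_l[q_l(n)-k,\,q_l(n)+k]=u_l,\qquad 1\le l\le m .
\end{equation}
\end{lem}

\begin{proof}
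Fix a graph presenting $\Sigma$, a vertex $o$, and $g_0\in\N$ such that any two vertices are
joined by paths of lengths $g_0$ and $g_0+1$. Consider a Markov chain on the graph which
gives positive probability to each edge, and let $\nu$ be its stationary distribution.
There is $c\in(0,1)$ such that each word of $\Sigma$ of length $2k+1$ has stationary
probability at least $c$. Choose $\ep>0$ with
$$\theta=(1+\ep)^m(1-c^m)<1 .$$
By primitivity there is $g\in\N$ such that, for $j\ge g$, the probability of going from any
vertex to a vertex $z$ in $j$ steps is at most $(1+\ep)\nu(z)$. Put $B=g+g_0+2k$.

Let $N$ be large, and run the chain from $o$ to get a path $z_0=o,z_1,\ldots,z_N$. Let
$w=w[0,N-1]$ be the label of $z_0\ldots z_{N-1}$. The Markov property gives:

\smallskip
\noindent$(*)$ {\it For any $j$ integers in $[B,N-B]$ which are pairwise more than $B$
apart, the joint law of the subwords of $w$ of length $2k+1$ centered at them is at most
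$(1+\ep)^j$ times the law of $j$ independent stationary words.}
\smallskip

Extend the path to two loops at $o$, of lengths $N+g_0$ and $N+g_0+1$. Form a new graph from
two cycles which carry the labels of these loops and share only their base vertex. The
lengths are coprime, so this graph presents a mixing sofic shift $\Sigma'\subset\Sigma$.
Each $y\in\Sigma'$ is a concatenation of blocks of length $N+g_0$ or $N+g_0+1$, all beginning
with $w$. Given such a decomposition, let its \emph{frame} be the set of starting positions
of the block containing $0$ and of its two neighbors. These three blocks cover $[-N,N]$.
There are at most $4(N+g_0+1)$ possible frames, and their list does not depend on $w$.

Fix frames $\Phi_1,\ldots,\Phi_m$ and words $u_1,\ldots,u_m$. Let $D=\max_l\deg q_l$ and
$R=\lfloor N^{1/(D+1)}\rfloor$. For large $N$ we have $|q_l(n)|\le N$ on $[1,R]$. For
$1\le n\le R$ put $\phi_l(n)=q_l(n)-t$, where $t$ is the largest element of $\Phi_l$ with
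$t\le q_l(n)$. If $y_l$ has frame $\Phi_l$ and $\phi_l(n)\in[B,N-B]$, then the left side of
\eqref{eq-windows} is the subword of $w$ centered at $\phi_l(n)$.

We choose $n_1,n_2,\ldots$ in $[1,R]$ one at a time, so that the numbers $\phi_l(n_j)$ lie in
$[B,N-B]$ and are pairwise more than $B$ apart. A candidate $n$ can fail only if
\begin{itemize}
\item $q_l(n)$ is within $B$ of $t$ or $t+N$, for some $l$ and $t\in\Phi_l$; or
\item $q_l(n)-q_{l'}(n)$ is within $B$ of $t-t'$, for some $l\neq l'$, $t\in\Phi_l$,
$t'\in\Phi_{l'}$; or
\item $q_l(n)$ is within $B$ of $t+\phi_{l'}(n_j)$, for some $l,l'$, some $t\in\Phi_l$ and
some $n_j$ already chosen.
\end{itemize}
Each $q_l$ and each $q_l-q_{l'}$ takes a given value at most $D$ times. So at most $Cj$
candidates fail at the $j$-th step, where $C$ depends only on $m,D,B$. We can therefore
choose $n_1,\ldots,n_s$ with $s=\lfloor R/(2C)\rfloor$.

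By $(*)$, the probability that for every $j\le s$ there is an $l$ such that the subword of
$w$ centered at $\phi_l(n_j)$ is not $u_l$ is at most
$$(1+\ep)^{ms}(1-c^m)^s=\theta^s .$$
There are $O(N^m)$ choices of frames and words, and $N^m\theta^s\to0$ as $N\to\infty$. So for
large $N$ some path works for all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-Y}]
It suffices to treat $r=1$. Indeed, an admissible family stays admissible on the line $\Z v$
if the top degree homogeneous parts of all $q_l$ and $q_l-q_{l'}$ are non-zero at $v$.

Enumerate the pairs consisting of an admissible family on $\Z$ and a number $k\in\N$.
Starting from $\Sigma_0=\{0,1\}^\Z$, let $\Sigma_j\subset\Sigma_{j-1}$ be given by Lemma
\ref{lem-sofic} for the $j$-th pair, and put $Y=\bigcap_j\Sigma_j$. A word of $Y$ is a word of
every $\Sigma_j$, so the density statement holds. Each point of $\Sigma_1$ contains both
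symbols, so $Y$ has no fixed point.
\end{proof}

\subsection{Two lemmas}

Define a system $(X_Y,T)$ by
$$X_Y=Y^{\Z\setminus\{0\}},\qquad (Tx)_c=S^cx_c\quad(c\in\Z\setminus\{0\}).$$
A product of different powers lets different iterates of $T$ act at the same speed on suitable
coordinates. This device appears in \cite[Example 3.6]{HSY21}.

A \emph{demand} is a triple $(c,Q,y)$, where $c\in\Z\setminus\{0\}$, $Q$ is a non-constant
integral polynomial on $\Z^r$, and $y\in Y$. A family of demands is \emph{consistent} if for any
two of its members $(c,Q,y)$ and $(c',Q',y')$,
$$cQ-c'Q'\ \text{is a constant}\ t\quad\Longrightarrow\quad c=c'\ \text{and}\ y=S^ty' .$$

\begin{lem}\label{lem-demand}
Let $P$ be a pattern, let $U\subset X_Y$, and let $U_c$ be the closure of $\{x_c:x\in U\}$.
Suppose there is a consistent family of demands which contains, for each $v\in\Z^r$, a demand
$(c,p(\cdot+v),y)$ with $p\in P$ and $y\notin U_c$. Then $N_P(x,U)$ is not syndetic for any
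$x\in X_Y$.
\end{lem}

\begin{proof}
Let $F\subset\Z^r$ be finite, and select one such demand for each $v\in F$. Call two of them
equivalent if their polynomials $cQ$ differ by a constant, and pick a representative in each class.
The polynomials $cQ$ of the representatives form an admissible family. By Theorem \ref{thm-Y} there
is a sequence $n_k\in\Z^r$ such that
$$(T^{Q(n_k)}x)_c=S^{cQ(n_k)}x_c\longrightarrow y$$
for each representative $(c,Q,y)$. By consistency this holds for all the selected demands. As the sets
$U_c$ are closed, $n_k+F$ is disjoint from $N_P(x,U)$ for large $k$.
\end{proof}

\begin{lem}\label{lem-cases}
If $P$ is not triangular, then one of the following holds.
\begin{enumerate}
\item[(a)] $\ell_p=0$ for some $p\in P$.
\item[(b)] There are distinct $p,q\in P$ with $\ell_p\ne0$, non-zero integers $a,b$, and a homomorphism
$L:\Z^r\to\Z$ with $L=a\ell_p$ on $H_p$ and $L=b\ell_q$ on $H_q$.
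\item[(c)] There are distinct $p_1,\ldots,p_m\in P$, $m\ge2$, and homomorphisms $L_i:\Z^r\to\Q$ with
$L_i=\ell_{p_i}$ on $H_{p_i}$ and $L_i=0$ on $H_{p_{i+1}}$, the indices being taken modulo $m$.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that (a) fails, so that each $p\in P$ can be moved while $0$ is fixed. Suppose that every non-empty
subset of $P$ had a member which can be moved while any one of the other members is fixed. Removing such
members one by one would list $P$ in reverse triangular order. Hence there is a non-empty subset with no
such member. It contains a cycle of distinct polynomials $p_1,\ldots,p_m$, $m\ge2$, such that $\ell_{p_i}$
vanishes on $H_{p_i}\cap K_{p_{i+1}}$ for each $i$.

So there is a homomorphism on $H_{p_i}+K_{p_{i+1}}$ which equals $\ell_{p_i}$ on the first summand and $0$
on the second. Extend it to $L_i:\Z^r\to\Q$. Since $L_i$ vanishes on the kernel of $\ell_{p_{i+1}}$, we have
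$L_i=\lambda_i\ell_{p_{i+1}}$ on $H_{p_{i+1}}$ for some $\lambda_i\in\Q$. If all $\lambda_i$ are zero, then (c)
holds. If $\lambda_i\neq0$, then (b) holds for $p=p_i$, $q=p_{i+1}$ and a suitable integer multiple $L$ of $L_i$.
\end{proof}

\subsection{Proof of Theorem B}

\begin{proof}[Proof of Theorem B]
Let $X$ be any minimal subsystem of $X_\Gamma\times X_Y$, and let $P$ be a pattern which is not triangular.
It suffices to show that $X_\Gamma$ or $X_Y$ rejects $P$.

Put $\eta=\frac12\min_{y\in Y}\rho(y,Sy)>0$. If $V,V'\subset Y$ have diameter less than $\eta$, then
\begin{equation}\label{eq-small}
V\cap S^{-1}V=\emptyset,\qquad\text{and}\qquad V\cap S^{-j}V'=\emptyset\ \text{ for some } j\in\{0,1\}.
\end{equation}
For the second statement, note that $\diam(V\cup V')<2\eta$ if $V$ meets $V'$.

In each case below we use finitely many coordinates $c$ of $X_Y$, depending only on $P$. We take $\delta$ so
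small that $\diam U<\delta$ implies $\diam U_c<\eta$ for these $c$, fix a non-empty set $U\subset X_Y$ with
$\diam U<\delta$, and verify the hypothesis of Lemma \ref{lem-demand}. Comparing top degree terms shows that
for $p\in P$ and non-zero $c,c'$,
\begin{equation}\label{eq-const}
c\,p(\cdot+v)-c'p(\cdot+v')\ \text{is a constant}\ t\quad\Longrightarrow\quad
c=c',\ \ v-v'\in H_p,\ \ t=c\,\ell_p(v-v').
\end{equation}
We follow the cases of Lemma \ref{lem-cases}.

\medskip
\noindent{\bf Case (a).} By \eqref{eq-small} there is $y\in Y\setminus U_1$. Since $\ell_p=0$, the demands
$(1,p(\cdot+v),y)$, $v\in\Z^r$, are consistent by \eqref{eq-const}.

\medskip
\noindent{\bf Case (b).} If $ap=bq$, then $a/b\ne1$ because $p\neq q$, and $X_\Gamma$ rejects $P$ by Proposition
\ref{prop-horo}. Assume that $ap\neq bq$.

\medskip
\noindent{\bf Claim:} {\it There is $\tau:\Z^r\to\{1,2\}$ such that
$\tau(v)\,a\,p(\cdot+v)-\tau(v')\,b\,q(\cdot+v')$ is non-constant for all $v,v'\in\Z^r$.}
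\medskip

If $ap(\cdot+v_0)-bq$ is non-constant for all $v_0$, take $\tau=1$. Otherwise fix $v_0$ for which it is constant.
Then $v_0\notin H_p$, since $ap-bq$ is non-zero and vanishes at $0$. As $\Z^r/H_p$ is torsion free, there is an
$H_p$-periodic $\tau:\Z^r\to\{1,2\}$ with $\tau(v+v_0)\ne\tau(v)$ for all $v$. Up to a constant, the polynomial in
the Claim equals
$$\tau(v)\,a\,p(\cdot+v)-\tau(v')\,a\,p(\cdot+v'+v_0).$$
If this is constant, then \eqref{eq-const} gives $\tau(v)=\tau(v')$ and $v\in v'+v_0+H_p$, contrary to the choice
of $\tau$. This proves the Claim.

For $t\in\{1,2\}$ use \eqref{eq-small} to choose $j_t\in\{0,1\}$ with $U_{ta}\cap S^{-j_t}U_{tb}=\emptyset$.
Fix $y\in Y$. For each $v\in\Z^r$, with $t=\tau(v)$, take the two demands
$$\big(ta,\ p(\cdot+v),\ S^{tL(v)}y\big),\qquad\big(tb,\ q(\cdot+v),\ S^{tL(v)+j_t}y\big).$$
Either the first point is outside $U_{ta}$ or the second is outside $U_{tb}$. By the Claim, consistency requires
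nothing of two demands of different kinds. For two demands of the same kind it follows from \eqref{eq-const},
because $L=a\ell_p$ on $H_p$ and $L=b\ell_q$ on $H_q$.

\medskip
\noindent{\bf Case (c).} Choose $c_1,\ldots,c_m\in\N$ such that each $c_iL_i$ is integer valued and the top degree
homogeneous parts of $c_1p_1,\ldots,c_mp_m$ are pairwise different. Fix $y\in Y$ and put
$$y_i(v)=S^{c_iL_i(v)}y,\qquad
\kappa_i(v)=\begin{cases}0&\text{if } y_i(v)\in U_{c_i},\\ 1&\text{otherwise.}\end{cases}$$
Let $e_1=1-\kappa_m$, and $e_i=\kappa_{i-1}$ for $2\le i\le m$. Take the demands
$$\big(c_i,\ p_i(\cdot+v),\ S^{e_i(v)}y_i(v)\big),\qquad 1\le i\le m,\ v\in\Z^r .$$
By the choice of the $c_i$, consistency requires nothing of two demands with different $i$. For equal $i$ it follows
from \eqref{eq-const}: we have $L_i=\ell_{p_i}$ on $H_{p_i}$, and $e_i$ is $H_{p_i}$-periodic because $L_{i-1}$
vanishes on $H_{p_i}$.

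If $S^{e_i(v)}y_i(v)\in U_{c_i}$, then $\kappa_i(v)=e_i(v)$ by \eqref{eq-small}. If this held for all $i$, we would get
$$\kappa_1(v)=\kappa_2(v)=\cdots=\kappa_m(v)=1-\kappa_1(v),$$
which is impossible. So for each $v$ there is $i$ with $S^{e_i(v)}y_i(v)\notin U_{c_i}$, as required.
\end{proof}

\section{The triangular case}

We now prove Theorem C and deduce Theorem A. We begin with the facts about nilsystems that are needed.

\subsection{Pro-nilfactors}

A \emph{nilsystem} is a translation on the quotient of a nilpotent Lie group by a cocompact lattice. An
\emph{$\IP_s$ set} is a set of the form
$$\Big\{\sum_{t\in\alpha}n_t:\ \emptyset\neq\alpha\subset\{1,\ldots,s\}\Big\},\qquad n_1,\ldots,n_s\in\Z .$$
The \emph{maximal $\infty$-step pro-nilfactor} of a minimal system is its quotient by the intersection of the
regionally proximal relations $\mathbf{RP}^{[k]}$, $k\in\N$, of Host, Kra and Maass \cite{HKM}. We use only the
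following properties. The first is \cite[Theorem 3.6]{DDMSY}, which rests on \cite{HKM,SY}. The other two are from
\cite[Section 3]{SY}.

\begin{thm}\label{thm-nilfactor}
Let $\pi:X\to Z$ be the map from a minimal system $(X,T)$ onto its maximal $\infty$-step pro-nilfactor.
\begin{enumerate}
\item $Z$ is an inverse limit of minimal nilsystems.
\item If $\pi(x)=\pi(x')$ and $U$ is a neighborhood of $x'$, then $N_T(x,U)$ contains an $\IP_s$ set for every $s$.
\item If $X$ is weakly mixing, then $Z$ is a point.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm-nil}
Let $(Z_i,T_i)$, $1\le i\le d$, be inverse limits of nilsystems.
\begin{enumerate}
\item {\rm(Leibman \cite{Leibman})} For integral polynomials $p_i$ on $\Z^r$, points $z_i\in Z_i$ and open sets
$W_i\subset Z_i$, the set $\{n\in\Z^r:T_i^{p_i(n)}z_i\in W_i,\ 1\le i\le d\}$ is empty or syndetic.
\item {\rm(Bergelson--Leibman \cite[Theorem 0.5]{BL})} For $D\in\N$ and $\ep>0$ there is $s\in\N$ with the following
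property. For all $z_i\in Z_i$ and all integral polynomials $q_i$ on $\Z$ of degree at most $D$ with $q_i(0)=0$, every
$\IP_s$ set contains an $f$ such that $\rho(T_i^{q_i(f)}z_i,z_i)<\ep$ for $1\le i\le d$.
\end{enumerate}
\end{thm}

The cited results are stated for nilmanifolds. In particular, (1) follows from the fact that on each coset of some
finite index subgroup of $\Z^r$ a polynomial orbit is well distributed in a subnilmanifold containing it. Both
statements pass to inverse limits: open sets pulled back from finite stages form a base, and two points are
$\ep$-close once their images at a suitable finite stage are close enough.

\subsection{The proof of Theorem C}

We need a finite form of the IP multiple recurrence theorem of Furstenberg and Weiss \cite{FW}. It is a standard
consequence of the Hales--Jewett theorem, and we include the argument.

\begin{lem}\label{lem-HJ}
Let $\sigma$ be a minimal action of an abelian group $K$ on a compact space $M$. Let $O\subset M$ be non-empty and open,
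let $e_1,\ldots,e_m\in K$ with $m\ge0$, and let $s\in\N$. If $A\subset\Z$ contains an $\IP_{s'}$ set for every $s'$, then
there are $\xi\in O$ and an $\IP_s$ set $F\subset A$ such that
$$\sigma^{fe_j}\xi\in O\qquad\text{for all } f\in F,\ 1\le j\le m .$$
\end{lem}

\begin{proof}
Fix $\zeta\in M$ and a finite set $E\subset K$ with $\bigcup_{g\in E}\sigma^{-g}O=M$. Put $e_0=0$. Let
$n_1,\ldots,n_{s'}$ generate an $\IP_{s'}$ set in $A$. For $w\in\{0,\ldots,m\}^{s'}$ put $k(w)=\sum_tn_te_{w_t}$, and color
$w$ by an element $g\in E$ with $\sigma^{g+k(w)}\zeta\in O$.

If $s'$ is large in terms of $m$, $s$ and $|E|$, the multidimensional Hales--Jewett theorem \cite[Chapter 2]{GRS} gives
disjoint non-empty sets $\alpha_1,\ldots,\alpha_s\subset\{1,\ldots,s'\}$, a word $w$ vanishing on their union, and a color
$g$, with the following property: every word which is constant on each $\alpha_i$ and agrees with $w$ elsewhere has color $g$.
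Take $\xi=\sigma^{g+k(w)}\zeta$, and let $F$ be generated by the numbers $\sum_{t\in\alpha_i}n_t$, $1\le i\le s$.
\end{proof}

Following \cite{HSY23}, we view a polynomial orbit as a point of a sequence space. Finite IP sets were used to lift
information from pro-nilfactors by Qiu \cite{Qiu}. The point of the argument below is that a shift which moves the $i$-th
coordinate agrees, on each earlier coordinate, with a shift which fixes the $i$-th one. So multiple recurrence can be applied
while the $i$-th coordinate is held at a single point.

\begin{proof}[Proof of Theorem C]
We may assume that $p_1,\ldots,p_d$ is a triangular order. Write $H_i,K_i,\ell_i$ for $H_{p_i},K_{p_i},\ell_{p_i}$, and put
$W_i=\Int\pi_i(U_i)$. Let $\Z^r$ act on $(X_1\times\cdots\times X_d)^{\Z^r}$ by $(\sigma^v\xi)(n)=\xi(n+v)$. Let $\Omega$ be the
orbit closure of the point $\omega$ given by
$$\omega_i(n)=T_i^{p_i(n)}x_i,\qquad 1\le i\le d,\ n\in\Z^r.$$
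We record three properties of $\Omega$.
\begin{enumerate}
\item[(i)] For $\xi\in\Omega$, $n\in\Z^r$ and $v\in H_i$ we have $\xi_i(n+v)=T_i^{\ell_i(v)}\xi_i(n)$.
\item[(ii)] For each $\xi\in\Omega$ there is $n$ with $\pi_j\xi_j(n)\in W_j$ for all $j$.
\item[(iii)] For each $\ep>0$ there is $s$ such that for all $\xi\in\Omega$ and $e\in\Z^r$, every $\IP_s$ set contains an $f$
with $\rho(\pi_j\xi_j(fe),\pi_j\xi_j(0))\le\ep$ for all $j$.
\end{enumerate}
Property (i) is a closed condition which holds on the orbit of $\omega$. For (ii), choose open sets $W_j'$ with
$\overline{W'_j}\subset W_j$ such that $\{n:\pi_j\omega_j(n)\in W'_j\text{ for all }j\}$ is non-empty. This set is syndetic by
Theorem \ref{thm-nil}(1). So there is a finite $E\subset\Z^r$ such that each $\xi$ in the orbit of $\omega$ has an $n\in E$ with
$\pi_j\xi_j(n)\in\overline{W_j'}$ for all $j$, and this passes to $\Omega$. For $\xi=\sigma^n\omega$, property (iii) is Theorem
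\ref{thm-nil}(2) applied to $q_j(f)=p_j(n+fe)-p_j(n)$. It passes to $\Omega$ since an $\IP_s$ set is finite.

Suppose that $\{n:\omega(n)\in U_1\times\cdots\times U_d\}$ is not syndetic. Then some point of $\Omega$ takes no value in
$U_1\times\cdots\times U_d$. Let $M$ be a minimal subset of its orbit closure. For $0\le i\le d$ consider the open subset of $M$
$$O_i=\{\xi\in M:\ \xi_j(0)\in U_j\ \text{for}\ j\le i,\ \ \pi_j\xi_j(0)\in W_j\ \text{for}\ j>i\}.$$
Then $O_d=\emptyset$ by the choice of $M$, and $O_0\ne\emptyset$ by (ii). So the following claim gives a contradiction.

\medskip
\noindent{\bf Claim:} {\it If $1\le i\le d$ and $O_{i-1}\neq\emptyset$, then $O_i\ne\emptyset$.}
\medskip

By triangularity, for $0\le j<i$ there is $v_j\in H_i\cap K_j$ with $\ell_i(v_j)\neq0$, where $K_0=\Z^r$. Replacing the $v_j$ by
multiples, we may assume that all $\ell_i(v_j)$ equal the same $c\in\N$. Put
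$$e=v_0,\qquad e_j=e-v_j\in K_i\quad(1\le j<i).$$
By (i), for all $\xi\in\Omega$ and $f\in\Z$,
\begin{equation}\label{eq-key}
\xi_i(fe)=T_i^{cf}\xi_i(0),\qquad\qquad \xi_j(fe)=\xi_j(fe_j)\quad(1\le j<i).
\end{equation}

Take a $K_i$-minimal subset of $M$. Its translates under $\Z^r$ are $K_i$-minimal, and since $M$ is minimal one of them, say $M'$,
meets $O_{i-1}$. By (i) the continuous map $\xi\mapsto\xi_i(0)$ is $K_i$-invariant. So it takes a single value $x$ on $M'$.

We have $\pi_i(x)\in W_i\subset\pi_i(U_i)$. By Theorem \ref{thm-nilfactor}(2), $N_{T_i}(x,U_i)$ contains an $\IP_{s'}$ set for every
$s'$. Among any $c$ integers some non-empty subfamily has its sum divisible by $c$, so an $\IP_{cs'}$ set contains an $\IP_{s'}$ set
of multiples of $c$. Hence
$$A=\{f\in\Z:T_i^{cf}x\in U_i\}$$
also contains an $\IP_{s'}$ set for every $s'$.

Choose $\ep>0$ and a non-empty relatively open subset $O$ of $M'$, contained in $O_{i-1}$, such that for $\xi\in O$ and $j>i$ the
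closed $\ep$-ball about $\pi_j\xi_j(0)$ lies in $W_j$. Let $s$ be given by (iii). Apply Lemma \ref{lem-HJ} to the action of $K_i$ on
$M'$. We obtain $\xi\in O$ and an $\IP_s$ set $F\subset A$ such that $\sigma^{fe_j}\xi\in O$ for all $f\in F$ and $1\le j<i$.

By \eqref{eq-key}, for every $f\in F$,
$$\xi_i(fe)=T_i^{cf}x\in U_i,\qquad\qquad \xi_j(fe)=(\sigma^{fe_j}\xi)_j(0)\in U_j\quad(1\le j<i).$$
By (iii), some $f\in F$ also satisfies $\pi_j\xi_j(fe)\in W_j$ for all $j>i$. For this $f$ we have $\sigma^{fe}\xi\in O_i$. This proves
the Claim and the theorem.
\end{proof}

\subsection{The proof of Theorem A and further consequences}

The first consequence needs no commutativity. For recurrence of non-commuting minimal maps without the requirement of bounded gaps,
see \cite{HSY24}.

\begin{cor}\label{cor-generic}
Let $T_1,\ldots,T_d$ be minimal homeomorphisms of a compact metric space $X$. There is a dense $G_\delta$ set $X_0\subset X$ such that
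for every $x\in X_0$, every neighborhood $U$ of $x$ and every triangular pattern $\{p_1,\ldots,p_d\}$ with $d$ elements, the set
$$\{n\in\Z^r:T_1^{p_1(n)}x\in U,\ldots,T_d^{p_d(n)}x\in U\}$$
is syndetic.
\end{cor}

\begin{proof}
The set valued map $z\mapsto\pi_i^{-1}(z)$ is upper semi-continuous. By Fort's theorem \cite{Fort} it is continuous at the points of a
dense $G_\delta$ set $Z_i'\subset Z_i$. A factor map of minimal systems sends non-empty open sets to sets with non-empty interior, so
$X_0=\bigcap_i\pi_i^{-1}(Z_i')$ is a dense $G_\delta$ set. If $x\in X_0$ and $U\ni x$ is open, then all fibers near $\pi_i(x)$ meet $U$,
that is, $\pi_i(x)\in\Int\pi_i(U)$. Hence the hypothesis of Theorem C holds with $n=0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Corollary \ref{cor-generic} gives (1)$\Rightarrow$(3). Clearly (3) implies (4), and it implies (2) because every system has a minimal
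subsystem. By Theorem B, each of (2) and (4) implies (1).

Assume (1), and let $\chi$ be as in (5). Let $(X,T)$ be its orbit closure under the shift, let $\pi$ be as in Theorem
\ref{thm-nilfactor}, and put $U=\{x\in X:x(0)=\chi(0)\}$. The open set $U\cap\pi^{-1}(\Int\pi(U))$ is non-empty, so it contains $T^a\chi$
for some $a$. By Theorem C, $N_P(T^a\chi,U)$ is syndetic. This is (5).

Finally, suppose that $P$ is not triangular. The system of Theorem B has a zero-dimensional minimal extension $(X',T)$, which also rejects
$P$, say with constant $\delta$. Partition $X'$ into clopen sets $V_1,\ldots,V_k$ of diameter less than $\delta$. Fix $x\in X'$ and define
$\chi$ by $T^ax\in V_{\chi(a)}$. Then $\chi$ is uniformly recurrent. The set in (5) is $N_P(T^ax,V_{\chi(a)})$, which is never syndetic.
So (5) implies (1).
\end{proof}

For linear forms, Theorem C describes all orbit closures when the maps $\pi_i$ are open.

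\begin{cor}\label{cor-orbit}
Let $p_1,\ldots,p_d$ be non-zero, pairwise non-proportional integer linear forms on $\Z^r$, and let $(X_i,T_i)$ be minimal systems for which
the maps $\pi_i:X_i\to Z_i$ are open. Let $\Z^r$ act on $X_1\times\cdots\times X_d$ by $T_1^{p_1(n)}\times\cdots\times T_d^{p_d(n)}$. Then
every orbit closure is minimal, and is the full preimage of an orbit closure in $Z_1\times\cdots\times Z_d$. In particular, if all $X_i$ are
weakly mixing, then the action is minimal.
\end{cor}

\begin{proof}
Suppose that the image of $x'$ in $Z_1\times\cdots\times Z_d$ lies in the orbit closure of the image of $x$. Since the $\pi_i$ are open,
Theorem C shows that $x$ visits each neighborhood of $x'$ at a syndetic set of times. This identifies the orbit closure of $x$, and the case
$x'=x$ shows that it is minimal. The last statement follows from Theorem \ref{thm-nilfactor}(3).
\end{proof}

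The dense $G_\delta$ set in Theorem A cannot be replaced by the whole space, and the interiors in Theorem C cannot be omitted.

\begin{exam}
Let $\alpha\in(0,1/3)$ be irrational. Define a Sturmian sequence by $x(n)=1$ if $n\alpha\in[0,\alpha)$ modulo $1$, and $x(n)=0$ otherwise.
Its orbit closure is minimal, and $U=\{y:y(0)=1\}$ is a neighborhood of $x$. The pattern $P=\{m,\,n,\,-m-n\}$ is triangular. Three numbers in
$[0,\alpha)$ have an integer sum only if they are all zero. Hence $N_P(x,U)=\{(0,0)\}$.
\end{exam}

\subsection{Some open questions}

For the pattern of finite sums there are no exceptional points \cite{SY}. In view of the example above, we ask

\begin{ques}
For which triangular patterns $P$ is every point of every minimal system uniformly recurrent along $P$?
\end{ques}

Corollary \ref{cor-generic} assumes that each transformation is minimal. It does not cover commuting transformations which are only jointly
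minimal, and we have not classified the patterns in that setting.

\begin{ques}
For which finite families of polynomial maps $\Z^r\to\Z^k$ does every $\Z^k$-system have a point whose multiple return sets are all syndetic?
\end{ques}

\end{document}
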